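# Local eigenvalue statistics of unitary matrix models with a rough potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the local limit of the reproducing kernel for the varying weight $e^{-nV}$ on the unit circle when, on some arc, $V$ behaves like a fractional Brownian motion of index $H\in(0,1)$. There the equilibrium measure is singular and the eigenvalue spacing is of order $n^{-1/H}$. Seen from a typical eigenvalue, the spectrum converges to a point process that depends only on $H$. This gives a one-parameter family of universality classes, different from the sine class and described by spaces of entire functions of zero exponential type.

*Keywords:* orthogonal polynomials with varying weights, unitary matrix models, universality, singular equilibrium measures, de Branges spaces.

## I. Introduction

Let $V$ be a continuous $2\pi$-periodic real function, and let $P_k^{(n)}$ be the polynomials in $e^{i\lambda}$ orthonormal with the weight $e^{-nV(\lambda)}$. Put $\psi_k^{(n)}=P_k^{(n)}e^{-nV/2}$. The unitary matrix model with eigenvalue density
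$$
\frac1{Z_n}\prod_{j<k}|e^{i\lambda_j}-e^{i\lambda_k}|^2\exp\Big\{-n\sum_{j=1}^nV(\lambda_j)\Big\}
$$
is determinantal with kernel $\sum_{k<n}\psi_k^{(n)}(\lambda)\overline{\psi_k^{(n)}(\lambda')}$. For every continuous $V$ (see [8]),
$$
\frac1n\sum_{k<n}|\psi_k^{(n)}(\lambda)|^2d\lambda\to\mu\quad\text{weakly}.\tag{1.1}
$$
The equilibrium measure $\mu$ minimizes $\int V\,dm-\iint\log|e^{i\lambda}-e^{i\lambda'}|\,dm\,dm$ among probability measures.

Local results need more regularity, and much work has gone into reducing it. Analytic potentials on the line were treated in [3], and potentials with a few derivatives in [4, 5]. On the circle, Poplavskyi found the asymptotics of the Verblunsky coefficients for four times differentiable $V$ in [1] and used them to prove edge universality in [2]. Levin and Lubinsky [6] obtained the sine kernel when $V'$ and the density of $\mu$ are continuous near the point. See [7] for a recent approach to general $\beta$. Smoothness cannot simply be dropped, since an isolated cusp $|x|^a$, $a<1$, changes the statistics at that point [9, 10]. In all these works $\mu$ has a density near the point studied.

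We consider potentials that are rough everywhere on an arc, the basic case being a continuous function chosen from Wiener measure. To our knowledge, no limit of the local statistics was known for such potentials. We assume that $V$ is random and satisfies two conditions.

**Condition C1.** *For some $\alpha>0$, $V$ is almost surely Hölder continuous of order $\alpha$.*

**Condition C2.** *There are an open arc $J$, $\sigma>0$ and $H\in(0,1)$ such that the law of the increments of $V/\sigma$ on $J$ is absolutely continuous with respect to that of the fractional Brownian motion $B$ with $\mathbf E(B(t)-B(t'))^2=|t-t'|^{2H}$.*

**Remark 1.** A Brownian bridge plus any periodic function with square integrable derivative is an example with $H=1/2$. Even potentials, as in [1], are obtained by reflecting a fractional Brownian motion on $[0,\pi]$. Outside $J$ only C1 is required.

We may take $\alpha\le H/2$. Put $H'=(1+H)/2$, $I_R=[-R,R]$ and $y=\operatorname{Im}z$. Let $\mathcal W$ be the space of real functions with
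$$
\|W\|=\sup_t\frac{|W(t)|}{(1+|t|)^{H'}}+\sup_{0<|t-t'|\le1}\frac{|W(t)-W(t')|}{(1+|t|)|t-t'|^\alpha}<\infty .
$$
Shifts and dilations act by $\theta_xW=W(x+\cdot)-W(x)$ and $S_RW=R^{-H}W(R\,\cdot)$. Let $\widehat W$ be the Poisson extension of $W$ to both half-planes. For $p\ge0$ define
$$
h_{W,p}=\text{the greatest subharmonic minorant of }\widehat W+2\pi p|y|,\qquad \mu_{W,p}=\frac1{4\pi}\Delta h_{W,p}.
$$
The measure $\mu_{W,p}$ is carried by $\mathbb R$. For $p=0$ we write $h_W$ and $\mu_W$.

**Proposition 2.** *For $W\in\mathcal W$, the entire functions $f$ of zero exponential type with $\int_{\mathbb R}|f|^2e^{-W}dt<\infty$ form a Hilbert space $\mathcal B_W$ with a reproducing kernel $K_W$.*

Let $\mathbf E_W$ refer to the determinantal process $X$ with kernel $K_W(t,t')e^{-(W(t)+W(t'))/2}$. Given a law $\mathsf Q$ of $W$, define a measure on point configurations by
$$
\Pi(G)=\int\mathsf Q(dW)\,\mathbf E_W\sum_{t\in X}\frac{\kappa(t)}{D_W(t)}\,G(X-t),\tag{1.2}
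$$
where $\kappa(t)=(1+t^2)^{-1}$ and $D_W=\kappa*\mu_W$.

Near a point $x$ we rescale the model by setting $r_n=(\sigma n)^{-1/H}$, $\ell_n=2\pi/r_n$ and
$$
W_n(t)=n\big(V(x+r_nt)-V(x)\big),\qquad h_n=h_{W_n,\,n/\ell_n}.
$$
Then $\Delta h_n/4\pi$ is the measure $n\mu$ in the variable $t$. Let $K_n$ be the reproducing kernel of
$$
\mathcal T_n=\operatorname{span}\{e^{\pi i(2k-n+1)z/\ell_n}:0\le k<n\}\subset L^2(I_{\ell_n/2},e^{-W_n}dt).
$$
Up to a unimodular conjugation, $K_n(t,t')e^{-(W_n(t)+W_n(t'))/2}$ is the rescaled correlation kernel. We use locally uniform convergence for $W_n$ and $K_n$, convergence in $L^1_{\rm loc}(\mathbb C)$ for $h_n$, and the vague topology for configurations.

Our main result is the following.

**Theorem 3.** *For each $H\in(0,1)$ there is a probability measure $\mathsf Q=\mathsf Q_H$ on $\mathcal W$, invariant under all $S_R$, for which (1.2) defines a probability measure $\Pi_H$. Under C1–C2 the following hold.*

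*(i) Let $J_0\subset J$ be a compact arc with $\mathbf E\mu(J_0)>0$. Choose $(V,x)$ with law proportional to $\mathbf P(dV)\mathbf 1_{J_0}(x)\mu(dx)$. Then $(W_n,h_n,K_n)$ converges in distribution to $(W,h_W,K_W)$, where $W$ has law $\mathsf Q_H$.*

*(ii) Let $X_j=\{(\lambda_k-\lambda_j+2\pi l)/r_n:k\le n,\ l\in\mathbb Z\}$. For $\phi\in C_c(J)$ and bounded continuous $G$,*
$$
\mathbf E\Big[\frac1n\sum_{j=1}^n\phi(\lambda_j)G(X_j)\,\Big|\,V\Big]\longrightarrow\Pi_H(G)\int\phi\,d\mu\quad\text{in probability}.\tag{1.3}
$$

*(iii) Under $\Pi_H$, the laws of $R^{-H}\#(X\cap I_R)$ are tight in $(0,\infty)$ as $R\to\infty$.*

Thus the limit depends neither on the sample of $V$, nor on the location in $J$, nor on the potential outside $J$. By (iii), the processes $\Pi_H$ are pairwise distinct and have density zero, unlike the sine process.

There is also a consequence for the orthogonal polynomials. Let $\mu^{(s)}$ be the equilibrium measure of mass $s$, which is the weak limit of $n^{-1}\sum_{k<sn}|\psi_k^{(n)}|^2d\lambda$.

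**Corollary 4.** *Let $0<s<s'$. Almost surely, on $J$, the measure $\mu^{(s)}$ is singular with respect to both Lebesgue measure and $\mu^{(s')}-\mu^{(s)}$.*

So the functions $\psi_k^{(n)}$ from disjoint ranges of $k/n$ asymptotically occupy disjoint sets in $J$.

**Remark 5.** We construct $\mathsf Q_H$ as a limit and have no closed formula for it. Extreme eigenvalues and $\beta\neq2$ are not treated.

The key observation is that the equilibrium density at a given point is the positive part of a concave functional of the potential. Hence a Gaussian potential seen from a $\mu$-typical point still has Gaussian concentration. This lets us compare distant scales without any Markov structure.

Several other tools are borrowed. Blow-up distributions and mass-stationarity come from [16, 17], the discretization of potentials from [18], and the use of de Branges spaces for limit kernels from [11] (see also [12]). Lemma 12 adapts Molchan's use of the location of the extremum [14]. The related problem of fractional Brownian motion near its maximum is studied in [15]. Equilibrium problems with rough data also appear, heuristically, in contact mechanics [13].

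Section II derives Theorem 3 and Corollary 4 from several lemmas. These lemmas and Proposition 2 are proved in Section III.

## II. Proof of basic results

We first identify the potential near a typical point. A *cylinder function* is a Lipschitz function of finitely many values $W(t_1),\dots,W(t_q)$.

**Theorem 6.** *There is a probability measure $\mathsf Q$ on $\mathcal W$, depending only on $H$ and invariant under all $S_R$, with $\mathsf Q(W\ge0\text{ on }\mathbb R)=0$ and the following property. Under C1–C2, for every bounded cylinder function $F$ and every bounded Borel $\phi$ with compact support in $J$,*
$$
\int\phi(x)\big(F(W_n)-\mathsf Q(F)\big)\mu(dx)\to0\quad\text{in }L^2(\mathbf P).\tag{2.1}
$$
*Moreover, $\|W_n\|$ is bounded in probability when $(V,x)$ is chosen as in Theorem 3(i).*

We recall some facts from [19, Ch. I], written in the variable $z$ rather than $e^{2\pi iz/\ell}$. Let $U$ be continuous and $\ell$-periodic, and let $p>0$. Then $\mu_{U,p}$ is the equilibrium measure with mass $p\ell$ per period, so that $\mu=\mu_{V,1/2\pi}$. The function
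$$
h_{U,p}(z)=2\int_0^\ell\log\Big|\sin\frac{\pi(z-t)}\ell\Big|\,\mu_{U,p}(dt)+\text{const}
$$
is continuous and equals $U$ on $\operatorname{supp}\mu_{U,p}$. By definition, $h_{U,p}$ is concave in $U$, and $|h_{U,p}-h_{U',p}|\le\|U-U'\|_\infty$.

**Lemma 7.** *(a) If $u\le v$ are subharmonic and $u$ is continuous, then $\Delta u\le\Delta v$ on $\{u=v\}$. In particular, $\mu_{U,p}$ increases with $p$.*

*(b) Let $U,U'$ be continuous and periodic, possibly with different periods, with $U-U'$ constant on $I_3$. Suppose that $h_{U,p}\le U(0)+L$ for $|z|\le3$ and $U'\ge U'(0)-L$ on $\mathbb R$. Then $\mu_{U,p}\le\mu_{U',p'}$ on $I_1$ for $p'\ge CL$, where $C$ is an absolute constant.*

Next we introduce reference potentials. Fix a smooth $w$ supported in $I_1$ with $\int w\ne0$. For a white noise $\zeta$ on $\mathbb R\times(0,\infty)$ put
$$
B_{a,b}(t)=\int_{a<r\le b}r^{H-1}w\Big(\frac{t-x}r\Big)\zeta(dx\,dr).
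$$
After $w$ is normalized, the increments of $B_{0,\infty}$ are those of fractional Brownian motion. Noise on $(\mathbb R/\ell\mathbb Z)\times(0,\ell/10]$ gives stationary periodic fields $B^\ell_{a,b}$, and we set $B^\ell=B^\ell_{0,\ell/10}$.

Let $|\gamma|_*$ be the Cameron–Martin norm for $B^\ell$, modulo constants. By Hölder's inequality, for events determined by increments,
$$
\mathbf P(B^\ell+\gamma\in\mathcal A)\le\mathbf P(B^\ell\in\mathcal A)^{1-\eta}e^{|\gamma|_*^2/2\eta},\qquad0<\eta<1.\tag{2.2}
$$

**Lemma 8.** *The constants below do not depend on $\ell$.*

*(a) If the $k_i$ are 1-separated, the covariance matrix of the variables $e^{k_iH}(B^\ell(e^{-k_i}t)-B^\ell(0))$ has norm at most $C|t|^{2H}$.*

*(b) Let $\chi\in C_c^\infty$, $R_i\le\ell$ and $R_{i+1}\le R_i/2$. The periodization $\gamma$ of $\sum c_iR_i^H\chi(t/R_i)$ satisfies $|\gamma|_*^2\le C_\chi\sum c_i^2$. For $\ell\ge10$, the periodization of a function $\gamma$ supported in $I_4$ has norm at most $C\|\gamma\|_{C^2}$.*

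*(c) On an interval of length at most $1/2$, the increments of $B_{0,\infty}$ and of all $B^\ell$, $\ell\ge1$, have equivalent laws. On two disjoint compact intervals of this kind, the joint law of the increments of $B_{0,\infty}$ is equivalent to the product of its marginals.*

Define the Palm measures
$$
\mathsf P_{\ell,p}(\mathcal A)=\frac1{p|I|}\,\mathbf E\int_I\mathbf 1_{\mathcal A}(\theta_xB^\ell)\,\mu_{B^\ell,p}(dx).
$$
By stationarity they are probability measures and do not depend on the interval $I$. The image of $\mathsf P_{1,1}$ under $S_{e^{-j}}$ is $\mathsf P^{(j)}=\mathsf P_{e^j,\,e^{-(1-H)j}}$. Put $\mathsf P_*=\sum_{p\in\mathbb N}2^{-p}\mathsf P_{1,p}$, and let $\mathcal F_a$ be the $\sigma$-field generated by $W|_{I_a}$.

**Lemma 9.** *(a) Let $Z$ be a finite vector of linear combinations of increments of $W$. Suppose that its covariance matrix for $W=B^\ell$ has norm at most $v$. Then, under $\mathsf P_{\ell,p}$, every 1-Lipschitz $f$ satisfies*
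$$
\mathbf E\,e^{u(f(Z)-\mathbf Ef(Z))}\le e^{vu^2/2},\qquad u\in\mathbb R .
$$
*(b) The mean $M(t)=\mathsf P_{\ell,p}(W(t))$ is even and nonnegative, and $\sqrt M$ is subadditive.*

**Lemma 10.** *Let $U$ be a random continuous periodic function, and let $I,I'$ be intervals of length $2a\le1/6$. If the increments of $U$ on the concentric triple $3I$ are absolutely continuous with respect to those of $B^1$, then*
$$
\mathbf E\int_I\delta_{\theta_xU}\,\mu_{U,p}(dx)\ll\mathsf P_*\quad\text{on }\mathcal F_a .
$$
*If its increments on $3I$ and $3I'$ are jointly absolutely continuous with respect to two independent copies of $B^1$, then the corresponding two-point measure over $I\times I'$ is absolutely continuous with respect to $\mathsf P_*\otimes\mathsf P_*$ on $\mathcal F_a\otimes\mathcal F_a$.*

**Lemma 11.** *For every large $m$ there is a measure $\mathsf R_m$ of the form $\mathsf P_{\ell',p'}$ such that*
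$$
\mathsf P^{(j)}(\mathcal A)\le\tfrac14+e^{C\sqrt m}\,\mathsf R_m(\mathcal A)^{1/2},\qquad m\le j\le4m,\quad\mathcal A\in\mathcal F_1 .
$$

**Lemma 12.** *Under $\mathsf P_{1,1}$, the variable $\min_{I_2}S_rW$ does not tend to $0$ in $L^2$ as $r\to0$.*

*Proof of Theorem 6.* Let $F$ be a cylinder function, not necessarily bounded. Put $F_k=F\circ S_{e^{-k}}$ and $a(k)=\mathsf P_{1,1}(F_k)$ for real $k$. We show that $a(k)$ converges as $k\to\infty$. After shifting $k$, we may assume that $F$ is $\mathcal F_1$-measurable.

By Lemmas 8(a) and 9(a), for 1-separated $k_i$ and under any $\mathsf P_{\ell,p}$,
$$
\mathbf E\exp\sum_ic_i(F_{k_i}-\mathbf EF_{k_i})\le\exp\Big(C\sum_ic_i^2\Big).\tag{2.3}
$$
In particular, the centered variables $F_{k_i}$ satisfy Bessel's inequality. Therefore
$$
F_k-\mathsf P_{\ell,p}(F_k)\to0\quad\text{weakly in }L^2(\mathsf P_{\ell,p}).\tag{2.4}
$$

Suppose two Palm measures are not mutually singular on some $\mathcal F_a$. Testing (2.4) against their minimum shows that the difference of their means of $F_k$ tends to zero. Now $\mathsf P_{1,1}\le p\,\mathsf P_{1,p}$ for $p\ge1$. By Lemmas 8(c) and 10, each $\mathsf P^{(j)}$ is nonsingular with some $\mathsf P_{1,p}$. Hence, for fixed $p\in\mathbb N$ and $j\ge0$,
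$$
\mathsf P_{1,p}(F_k)-a(k)\to0,\qquad a(k+j)-a(k)\to0.\tag{2.5}
$$

To exclude slow oscillations, put $\bar a(k,m)=m^{-1}\sum_{i=0}^{m-1}a(k+i)$. For $k\ge0$, the variable $\bar F=m^{-1}\sum_{i=0}^{m-1}F_{k+i}$ has mean $\bar a(k+j,m)$ under $\mathsf P^{(j)}$. By (2.3), under any Palm measure it deviates from its mean by more than $u$ with probability at most $2e^{-cmu^2}$.

So the event $|\bar F-\bar a(k+j,m)|\le Cm^{-1/2}$ has $\mathsf P^{(j)}$-probability at least $3/4$. For $j\in[m,4m]$, Lemma 11 gives it $\mathsf R_m$-probability at least $e^{-C\sqrt m}$. Concentration under $\mathsf R_m$ then yields $|\bar a(k+j,m)-\mathsf R_m(\bar F)|\le Cm^{-1/4}$. Consequently
$$
|\bar a(k,m)-\bar a(k,2m)|\le Cm^{-1/4}\quad(k\ge m),
$$
$$
|\bar a(k,m)-\bar a(m,m)|\le Cm^{-1/4}\quad(m\le k\le4m).
$$
Summing over dyadic $m$ shows that $\bar a(2^i,2^i)$ has a limit $a_\infty$, and that $|\bar a(k,m)-a_\infty|\le Cm^{-1/4}$ for large dyadic $m$ and all $k\ge m$. By (2.5), $a(k)\to a_\infty$.

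Take $F=W(1)$. We obtain $M(t)\le C|t|^H$ for each $\mathsf P_{1,p}$, and Lemma 9(b) gives the scale invariant bound
$$
|M(t)-M(t')|\le C(|t|+|t'|)^{H/2}|t-t'|^{H/2}.
$$
The centered increments of $S_rW$ are sub-Gaussian with variance parameter $C|t-t'|^{2H}$. Kolmogorov's chaining estimate therefore gives $\sup_r\mathsf P_{1,p}(\|S_rW\|^4)<\infty$.

Thus, under every $\mathsf P_{1,p}$, the law of $S_rW$ converges as $r\to0$ to one measure $\mathsf Q$ on $\mathcal W$. It is invariant under dilations. Inequality (2.3) passes to $\mathsf Q$, so the ergodic averages of bounded cylinder functions converge to constants, and $\mathsf Q$ is ergodic. The invariant event $\{W\ge0\}$ cannot have probability one, by Lemma 12. Hence it has probability zero.

We return to $V$. For bounded $F$, (2.4) and (2.5) show that $F_k-\mathsf Q(F)\to0$ weak-$*$ in $L^\infty(\mathsf P_*)$. Its tensor square then tends to zero weak-$*$ in $L^\infty(\mathsf P_*\otimes\mathsf P_*)$.

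Write the second moment of (2.1) as an integral over $J\times J$. The diagonal is negligible because $\mu$ has no atoms. Its complement is a countable union of squares $I\times I'$ to which Lemma 10 applies with $U=V/\sigma$, by C2 and Lemma 8(c). Since $W_n=S_{r_n}\theta_xU$, each Borel part of such a square contributes $o(1)$. Dominated convergence gives (2.1).

Finally, the part of $\|W_n\|$ involving only $|t|,|t'|\le a/r_n$ is bounded in probability by Lemma 10. For the remaining $t$ we have $n\le C|t|^H$, and C1 gives the bound. $\blacksquare$

We turn to the kernels, writing $\mu_h=\Delta h/4\pi$. Call $(W,h)$ *admissible* if $W\in\mathcal W$, the function $h$ is subharmonic, even in $y$ and harmonic off $\mathbb R$, and
$$
h\le\widehat W,\qquad h(0)=W(0)=0,\qquad h=W\ \text{on }\operatorname{supp}\mu_h .
$$
Such an $h$ is continuous, by the continuity principle. It has order at most $H'<1$, so (see [22])
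$$
h(z)=h(i)+2\int\log\Big|\frac{z-t}{i-t}\Big|\,\mu_h(dt).\tag{2.6}
$$

Admissible pairs with $\|W\|\le L$ form a compact set. This follows from the compactness theorem for subharmonic functions and Hartogs' inequality $\limsup h_n(z_n)\le h(z)$ for $z_n\to z$; see [21, Thm. 4.1.9]. The same argument produces admissible limits if we only have $h_n\le\widehat W_n+2\pi p_n|y|$ with $p_n\to0$.

Shifts act on $\omega=(W,h,K)$ by
$$
\theta_t\omega=\big(\theta_tW,\ h(\cdot+t)-W(t),\ e^{-W(t)}K(\cdot+t,\cdot+t)\big).
$$
A random triple, or a random pair $(W,h)$, is *mass-stationary* if for all measurable $\Phi\ge0$
$$
\mathbf E\int\Phi(\omega,t)\,\mu_h(dt)=\mathbf E\int\Phi(\theta_t\omega,-t)\,\mu_h(dt).\tag{2.7}
$$

**Lemma 13.** *(a) Mass-stationarity of pairs is preserved by dilations, mixtures and weak limits. Every limit in law of the triples in Theorem 3(i) is mass-stationary.*

*Now let $\omega$ be mass-stationary.*

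*(b) If a.s. $\theta_t\omega\in\mathcal A$ for $\mu_h$-almost all $t$, then $\omega\in\mathcal A$ a.s. on $\{\mu_h\ne0\}$.*

*(c) Let $\nu=\nu_\omega\ge0$ be a locally finite measure with $\nu_{\theta_t\omega}=\nu_\omega(\cdot+t)$. Let $R\to\infty$ in probability along a sequence of scales independent of $\omega$. Suppose that $R^{-H}\nu(I_{2R})\to0$ in probability, and that $R^H/\mu_h(I_{\varepsilon R})$ is bounded in probability for each $\varepsilon>0$. Then $\nu=0$ a.s.*

Put $\rho_W(t)=K_W(t,t)e^{-W(t)}$ and $\mathcal P[\rho](z)=\int2y\rho(t)|t-z|^{-2}dt$.

**Lemma 14.** *If $W\in\mathcal W$ and $\mathcal B_W\ne\{0\}$, there is a subharmonic function $v$, harmonic off $\mathbb R$, such that*
$$
v(z)\le\widehat W(z)+C_W\log(2+|z|)-\log|y|,\qquad|\mathcal P[\rho_W]-\partial_yv|\le2/y\quad(y>0),
$$
*and $v(iY)=\log K_W(iY,iY)+O(\log Y)$ as $Y\to\infty$.*

**Lemma 15.** *Let $W_n$ be deterministic and $\ell_n$-periodic, with $\|W_n\|\le L$. Then the kernels $K_n$ are locally bounded. Suppose also that $(W_n,h_n,K_n)\to(W,h,K)$ with $\mu_h(\mathbb R)=\infty$, and put $\rho(t)=K(t,t)e^{-W(t)}$. Then $K_W-K$ is a nonnegative definite kernel, and as $Y\to\infty$,*
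$$
\log K(iY,iY)\ge h(iY)-O(\log Y),\tag{2.8}
$$
$$
\int\rho(t)\log\frac{Y^2+t^2}{1+t^2}\,dt=\log K(iY,iY)+O(\log Y).\tag{2.9}
$$

The values of $h_W$ and the quadratic forms of $K_W$ are upper semicontinuous in $W$ on $\{\|W\|\le L\}$, by compactness and Fatou's lemma. Hence they are measurable.

*Proof of Theorem 3.* By Theorem 6 and Lemma 15, the triples in (i) are tight. Let $(W,h,K)$ be a subsequential limit. It is mass-stationary, $W$ has law $\mathsf Q$, and $(W,h)$ is admissible because $n/\ell_n\to0$. Such limits exist for every $H$, since one can take $V=B^{2\pi}$.

**Step 1: $h=h_W$.** Let $\log R$ be uniform on $[0,T]$ and independent of $\omega$. The law of $(S_RW,S_Rh_W)$ does not depend on $T$. Along a subsequence $T\to\infty$, the triples $(S_RW,S_Rh,S_Rh_W)$ therefore converge in law to a triple $(W',g,h_{W'})$. The pair $(W',g)$ is admissible, mass-stationary and dilation invariant in law, and $W'$ has law $\mathsf Q$.

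If $\mu_g=0$, then $g=0$ by (2.6), so $W'\ge0$. By Theorem 6 this has probability zero. Lemma 13(b) and the differentiation theorem for measures now show that a.s. $0\in\operatorname{supp}\mu_g$ and
$$
\inf_{c\ge0}\frac{|\mu_{W'}-c\mu_g|(I_r)}{\mu_g(I_r)}\to0\qquad(r\to0).
$$
The law of this quantity does not depend on $r$, so it vanishes for every $r$. Thus $\mu_{W'}=c\mu_g$, and (2.6) gives $h_{W'}=cg$.

On $\operatorname{supp}\mu_g$ we have $W'=g\le h_{W'}\le W'$. If $c\ne1$, it follows that $g=0$ there. By (2.6), $g$ is concave on each bounded gap of the support, and it increases away from the support on an unbounded gap. Then $W'\ge g\ge0$, which again has probability zero.

Hence $g=h_{W'}$. In particular, $\mathsf Q$-a.s. the measure $\mu_W$ has no atoms and contains $0$ in its support. By dilation invariance its total mass is infinite.

For the original pair, $\nu=\mu_W-\mu_h\ge0$ by Lemma 7(a). The convergence just proved verifies the hypotheses of Lemma 13(c). So $\nu=0$ and $h=h_W$.

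**Step 2: $K=K_W$.** By Skorokhod's theorem, applied with $\|W_n\|$ as an extra coordinate, the conclusions of Lemma 15 hold a.s. We claim that, in probability as $R\to\infty$,
$$
R^{-H}\big(\log K_W(iR,iR)-h_W(iR)\big)\to0,\tag{2.10}
$$
$$
R^{-H}\int f(t/R)\big(\rho_W(t)dt-\mu_W(dt)\big)\to0,\qquad f\in C_c(\mathbb R).\tag{2.11}
$$

By Lusin's theorem, choose a compact set $\mathcal K\subset\{\|W\|\le L\}$ with $\mathsf Q(\mathcal K)>1-\varepsilon$ on which $W\mapsto h_W$ is continuous. Fix $\omega$ and consider any sequence $R\to\infty$ with $S_RW\in\mathcal K$ and $S_RW\to W'$. Let $v$ be as in Lemma 14.

Every limit $v'$ of $S_Rv$ is a subharmonic minorant of $\widehat{W'}$, so $v'\le h_{W'}$. By (2.8) and $K\le K_W$, we also have $v'(i)\ge h_{W'}(i)$. The maximum principle gives $v'=h_{W'}$ in the upper half-plane, where the convergence is locally uniform with derivatives. By Lemma 14, the Poisson integrals of the rescaled measures $\rho_Wdt$ converge to that of $\mu_{W'}$. So (2.10) and (2.11) hold along the sequence. Since $\mathbf P(S_RW\notin\mathcal K)<\varepsilon$, the claim follows.

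Integrating the derivative estimate of Lemma 14 gives (2.9) for $\rho_W$ and $K_W$. Subtracting (2.9) for $\rho$ and $K$, and using (2.8) and (2.10), we get
$$
Y^{-H}\int(\rho_W-\rho)(t)\log\frac{Y^2+t^2}{1+t^2}\,dt\to0\quad\text{in probability}.
$$
Take $Y=4R$ and apply Lemma 13(c) to $\nu=(\rho_W-\rho)dt$. The nonnegative definite kernel $K_W-K$ vanishes on the real diagonal, hence identically. This proves (i).

**Step 3: $\Pi(1)\ge1$.** Put $\kappa_R(t)=\kappa(t/R)$ and $D_R=\kappa_R*\mu_W$. Apply (2.7) to
$$
\Phi(\omega,x)=\int\rho_W(t)\frac{\kappa_1(t)\,\kappa_R(t-x)}{D_1(t)\,D_R(t)}\,dt .
$$
It gives $\Pi(1)=\mathbf E\int\rho_W\kappa_RD_R^{-1}dt$ for every $R$. Let $R\to\infty$. By (2.11), dilation invariance and Fatou's lemma,
$$
\Pi(1)\ge\mathbf E\int\frac{\kappa(t)}{D_W(t)}\mu_W(dt)=\mathbf E\int\frac{\kappa(t)}{D_W(0)}\mu_W(dt)=1 .
$$
The middle equality is again (2.7).

**Step 4: proof of (ii) and (iii).** We may assume $\phi\ge0$ and $0\le G\le1$. Denote the left side of (1.3) by $T_n(G)$. Let $X$ be the periodic eigenvalue configuration in the variable $t=(\lambda-x)/r_n$, and put
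$$
D_n(t)=(\kappa*\mu_{h_n})(t)=\tfrac12\partial_yh_n(t+i).
$$
Distribute the unit mass of each $\lambda_j$ over $\mu$, with density proportional to $\kappa((\lambda_j-x)/r_n)$. This gives the identity
$$
T_n(G)=\int_0^{2\pi}\mu(dx)\,\mathbf E\Big[\sum_{t\in X}\phi(x+r_nt)\frac{\kappa(t)}{D_n(t)}G(X-t)\,\Big|\,V\Big].
$$

Let $\chi\in C_c(\mathbb R)$ with $0\le\chi\le1$. Let $\Psi_n$ be the inner expectation with $\phi(x+r_nt)$ replaced by $\chi(t)$, and let $\Psi(W)$ be the analogous quantity in (1.2). Locally uniform convergence of kernels implies weak convergence of determinantal processes [25], with bounded moments of the local counts. Hence (i) gives $(W_n,\Psi_n)\to(W,\Psi(W))$ in law.

Approximate $\min(\Psi,L)$ in $L^1(\mathsf Q)$ by a bounded cylinder function $F$. Then $\min(\Psi_n,L)$ is close to $F(W_n)$ in mean for large $n$, and (2.1) yields
$$
\int\phi\,\min(\Psi_n,L)\,d\mu\to\mathsf Q(\min(\Psi,L))\int\phi\,d\mu\quad\text{in probability}.
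$$
This is trivial if $\int\phi\,d\mu=0$ a.s. Using the uniform continuity of $\phi$, and letting $L\uparrow\infty$ and $\chi\uparrow1$, we find that for each finite $c<\Pi(G)$,
$$
T_n(G)\ge c\int\phi\,d\mu-o(1)\quad\text{in probability}.
$$
By (1.1), $T_n(1)\to\int\phi\,d\mu$. The case $V=B^{2\pi}$ therefore shows $\Pi(1)\le1$, so $\Pi(1)=1$. The lower bounds for $G$ and $1-G$ now give (1.3).

For (iii), note that $R^{-H}\int_{I_R}\rho_W$ is tight in $(0,\infty)$ by (2.11). The variance of a determinantal count is at most its mean, so the counts have the same property. Passing to $\Pi$ involves only an absolutely continuous change of the law of $(W,X)$ and a finite random shift. Both preserve tightness. $\blacksquare$

*Proof of Corollary 4.* Replacing $V$ by $V/s$, we may take $s=1$. Choose $(V,x)$ as in Theorem 3(i). Then $n\mu(x+I_{r_n})$ has a positive limit in law, while $nr_n\to0$. Thus $\mu$ has no absolutely continuous part on $J$.

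The functions $h_n'=h_{W_n,s'n/\ell_n}$ lie between $h_n$ and $\widehat W_n+o(1)|y|$. By maximality of $h_W$, they have the same limit as $h_n$. Hence $\mu^{(s')}(x+I_{r_n})/\mu(x+I_{r_n})\to1$ in probability. So the derivative of $\mu^{(s')}-\mu$ with respect to $\mu$ vanishes on $J$. $\blacksquare$

## III. Auxiliary results

*Proof of Proposition 2.* Let $f\in\mathcal B_W$. Since $\log^+|f|^2\le|W|+|f|^2e^{-W}$ on $\mathbb R$, the function $f$ belongs to the Cartwright class. As its type is zero, $\log|f|$ is bounded by its Poisson integral [24, Lect. 16]. Jensen's inequality gives, with $p=0$,
$$
\log|f(z)|^2\le\widehat W(z)+2\pi p|y|+\log\big(C\|f\|^2/|y|\big).\tag{3.1}
$$
Averaging over unit circles yields $|f(z)|^2\le\|f\|^2\exp\big(C(1+\|W\|)(1+|z|)^{H'}\big)$. So evaluations are bounded, and completeness follows from Fatou's lemma.

The same argument proves (3.1) for $f\in\mathcal T_n$, with $W=W_n$, $p=n/\ell_n$ and $|y|\le\ell_n$. $\blacksquare$

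*Proof of Lemma 7.* (a) The functions $v_\varepsilon=\max(u+\varepsilon,v)$ converge uniformly to $v$ and equal $u+\varepsilon$ on a neighborhood of $\{u=v\}$. For compact $E\subset\{u=v\}$ we get $\Delta v(E)\ge\limsup\Delta v_\varepsilon(E)=\Delta u(E)$.

(b) Assume $U(0)=U'(0)=0$. Take a smooth $0\le\chi\le1$ that vanishes on $I_1$ and equals $1$ off $I_2$. Put $b=c|y|-\widehat\chi$, where $c=\sup|\partial_y\widehat\chi|$. Then $b$ is subharmonic, $b=-\chi$ on $\mathbb R$, and $b\le-1+(2c+1)|y|$ on the circle $|z|=3$.

For $p'\ge CL$, the function $u=h_{U,p}+2Lb$ is at most $v_0=-L+2\pi p'|y|$ on that circle. The function equal to $\max(u,v_0)$ in the disc and to $v_0$ outside is subharmonic. It is at most $U'$ on $\mathbb R$ and at most $2\pi p'|y|+O(1)$ everywhere. Hence $u\le h_{U',p'}$ in the disc, with equality on $I_1\cap\operatorname{supp}\mu_{U,p}$. Now apply (a). $\blacksquare$

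*Proof of Lemma 8.* (a) Put $R_i=e^{-k_i}|t|$ and $g(u)=\min(u^H,u^{H-1})$. The white noise representation bounds the variance of a linear combination by
$$
C|t|^{2H}\int_0^\infty\Big(\sum_i|c_i|\,g(r/R_i)\Big)^2\frac{dr}r .
$$
Since $\sum_ig(r/R_i)\le C$ and $\int g(u)\,du/u<\infty$, the Schwarz inequality gives the claim.

(b) At a frequency $\xi\ne0$, the Fourier coefficient of $B^\ell$ has variance
$$
\ell^{-1}\int_0^{\ell/10}r^{2H}|\widetilde w(r\xi)|^2dr\ge c\,\ell^{-1}|\xi|^{-1-2H},
$$
where the tilde denotes the Fourier transform. So the periodization of a function $\gamma$ has squared norm at most $C\ell^{-1}\sum_\xi|\xi|^{1+2H}|\widetilde\gamma(\xi)|^2$. This proves the second assertion.

For the first, the bound becomes $C\ell^{-1}\sum_{\xi\neq0}|\xi|^{-1}|\sum_ic_ig(R_i\xi)|^2$ with $g(u)=|u|^{1+H}\widetilde\chi(u)$. Both $\sum_i|g(R_i\xi)|$ and $\ell^{-1}\sum_{\xi\ne0}|\xi|^{-1}|g(R_i\xi)|$ are bounded, and the Schwarz inequality applies again.

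(c) For small $a$, the field $B_{0,a}$ has spectral density at least $c(1+|\xi|)^{-1-2H}$. Its Cameron–Martin space therefore contains $C_c^\infty$. Adding the independent smooth field $B_{a,\infty}$ does not change the measure class of its increments on a bounded set. The periodic case is the same. On our intervals $B_{0,a}$ and $B^\ell_{0,a}$ have equal laws, and the restrictions of $B_{0,a}$ to sets more than $2a$ apart are independent. $\blacksquare$

*Proof of Lemma 9.* (a) For a real trigonometric polynomial $T$ of period $\ell$, put
$$
\tau(T)=\liminf_{k\to\infty}\frac k{2\pi}\big(h_{T,p}(i/k)-T(0)\big)\in[-\infty,\infty).
$$
This is a concave function of $T$, so its positive part $\tau^+$ is log-concave.

For large $p'$, the function $\widehat T+2\pi p'|y|$ is itself subharmonic. By Lemma 7(a), $\mu_{T,p}$ therefore has a bounded density. This density equals $\tau^+(\theta_xT)$ for almost every $x$. Where $h_{T,p}(x)=T(x)$, this is Fatou's theorem on Poisson integrals, and elsewhere both sides vanish.

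Write $B=B^\ell$ and let $T_N$ be its Fejér means. In the definition of $\mathsf P_{\ell,p}$, replace $\mu_{B,p}$ by $\mu_{T_N,p}$. By stationarity, the resulting measure has density $\tau^+(T_N)/p$ with respect to the law of $B-B(0)$.

The pair $(Z,T_N)$ is a linear image of a finite-dimensional standard Gaussian vector, of which $f(Z)$ is a $\sqrt v$-Lipschitz function. A standard Gaussian measure with a log-concave weight satisfies the Gaussian Laplace bound for Lipschitz functions [20]. This is the required inequality for the approximating measures.

Since $T_N\to B$ uniformly, these measures converge weakly to $\mathsf P_{\ell,p}$. The uniform bound forces the means to converge, and it passes to the limit.

(b) The law of $B$ is invariant under reflection, so $M$ is even. Let $B_k(x)=\xi_k\cos\omega_kx+\eta_k\sin\omega_kx$ be the Fourier components of $B$. With Fejér summation,
$$
M(t)=\sum_kb_k(1-\cos\omega_kt),\qquad b_k=-\frac1{p\ell}\mathbf E\int_0^\ell B_k\,d\mu_{B,p}.
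$$
The minimal energy is concave in $\xi_k$, with supergradient $\int\cos\omega_kx\,d\mu_{B,p}$. This integral is therefore nonincreasing in $\xi_k$, and similarly for $\eta_k$. The coefficients are independent and centered, so $b_k\ge0$. Subadditivity of $\sqrt M$ follows from that of $|\sin|$ and Minkowski's inequality. $\blacksquare$

*Proof of Lemma 10.* For a function $f$ on $3I$, let $\bar f$ be its 1-periodic extension by linear interpolation. Put $\nu_f=\sum_{p\in\mathbb N}2^{-p}\mu_{\bar f,p}|_I$. Lemma 7(b), rescaled, gives
$$
\mu_{U,p}|_I\ll\nu_{U|3I},\qquad\nu_{B^1|3I}\ll\sum_{p\in\mathbb N}2^{-p}\mu_{B^1,p}.
$$
Let $\mathcal A\in\mathcal F_a$ with $\mathsf P_*(\mathcal A)=0$. Then $\nu_f\{x:\theta_xf\in\mathcal A\}=0$ a.s. for $f=B^1|_{3I}$. By absolute continuity the same holds for $f=U|_{3I}$, which proves the first assertion. For the second, use $\nu_f\otimes\nu_{f'}$ in the same way. $\blacksquare$

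*Proof of Lemma 11.* Put $\ell=e^j$, $p=\ell^{H-1}$ and $\Lambda=m^{1/(1-H)}$. Split $B=B^\ell$ into the independent fields $B_1=B^\ell_{0,\Lambda}$ and $B_2=B^\ell_{\Lambda,\ell/10}$. Construct a copy $B_0$ of $B^{10\Lambda}$, independent of $B_2$, using the same noise as $B_1$ for $|x|\le\Lambda+3$. Then $B_0=B_1$ on $I_3$. Define
$$
\Omega_i=\{\|B_i\|_\infty\le\Lambda\}\ \ (i=0,1),\qquad
\Omega_2=\{\|B_2'\|_\infty,\|B_2''\|_\infty\le1,\ \|B_2\|_\infty\le m\ell^H\}.
$$
Each threshold is at least $cm$ times the corresponding standard deviation. By Gaussian concentration on unit intervals, $\Omega=\Omega_0\cap\Omega_1\cap\Omega_2$ satisfies $\mathbf P(\Omega^c)\le C\ell e^{-cm^2}$.

Write $h=h_{B,p}$. On $\Omega_1\cap\Omega_2$ we have $|B(t)-B(0)|\le2\Lambda+\min(|t|,\ell)$. Since $\log\ell\le4\Lambda$,
$$
|\widehat B(z)-B(0)|\le C\Lambda,\qquad|z|\le3.\tag{3.2}
$$

Suppose that $\operatorname{supp}\mu_{B,p}$ contains a point $x\in I_1$. The mean of $h$ over $|z-x|=2$ is at least $B(x)$. So the nonnegative function $\widehat B+2\pi p|y|-h$, which is harmonic off $\mathbb R$, has mean at most $C\Lambda$ there. Harnack's inequality gives $h(i)\ge B(0)-C\Lambda$. As $|h-h_{B_2,p}|\le\Lambda$, the event
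$$
\mathcal N=\Omega_2\cap\{h_{B_2,p}(i)\ge B_2(0)-C_1\Lambda\}
$$
occurs for a suitable $C_1$. This event depends only on $B_2$. We claim that
$$
\mathbf P(\mathcal N)\le p\,e^{C\sqrt m}.\tag{3.3}
$$

Let $0\le\chi\le1$ be smooth, equal to $1$ on $I_1$ and supported in $I_2$. Let $\gamma$ be the periodization of $\Lambda^2\chi(t/R)$, where $R=\Lambda^{2/H}$. Then $|\gamma|_*\le C$. Put $h'=h_{B-\gamma,p}$ and $\mu'=\mu_{B-\gamma,p}$. On $\mathcal N\cap\Omega_1$, (3.2) and $\widehat\gamma(i)\ge\Lambda^2/2$ give
$$
h(i)-h'(i)\ge\Lambda^2/4.\tag{3.4}
$$

Let $\nu$ be the restriction of $\mu'$ to $\{\gamma>0\}$. Denote its mass per period by $\varepsilon$, and suppose that $\varepsilon<1$. Put $s=p\ell=\ell^H$ and
$$
u(z)=2\int_0^\ell\log\Big|\sin\frac{\pi(z-t)}\ell\Big|\,\nu(dt).
$$
The function $(1-\varepsilon/s)h-h'+u$ is bounded, continuous, and subharmonic off $\operatorname{supp}(\mu'-\nu)$. On that support $h\le B=h'$ and $u\le0$. By the maximum principle, the function is at most $(\varepsilon/s)\|B\|_\infty\le2m\varepsilon$ everywhere.

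Since $-u(i)\le2\varepsilon\log\ell$ and $h(i)\le\|B\|_\infty+2\pi$, we obtain $h(i)-h'(i)\le Cm$. This contradicts (3.4) for large $m$. Thus $\mu'(I_{2R})\ge1$ on $\mathcal N\cap\Omega_1$.

Markov's inequality gives $\mathbf P(\mu_{B,p}(I_{2R})\ge1)\le4Rp$. By independence and (2.2) with $\eta=m^{-1/2}$,
$$
\mathbf P(\mathcal N)\le2\,\mathbf P(\mathcal N\cap\Omega_1)\le2(4Rp)^{1-\eta}e^{C/\eta}.
$$
This proves (3.3).

Finally, let $U'$ be $B_0$ plus the $10\Lambda$-periodization of $\chi_1\cdot(B_2-B_2(0))$. Here $\chi_1$ is a smooth cutoff equal to $1$ on $I_3$ and supported in $I_4$. Then $U'-B$ is constant on $I_3$. On $\Omega$, Lemma 7(b) gives $\mu_{B,p}\le\mu_{U',p'}$ on $I_1$, with $p'=C_2\Lambda$. Put $\mathsf R_m=\mathsf P_{10\Lambda,p'}$ and
$$
Z(U)=\int_{I_1}\mathbf 1_{\mathcal A}(\theta_xU)\,\mu_{U,p'}(dx)\le10\Lambda p'.
$$
We obtain
$$
\mathsf P^{(j)}(\mathcal A)\le\ell\,\mathbf P(\Omega^c)+\frac1{2p}\mathbf E\big[\mathbf 1_{\mathcal N}Z(U')\big].
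$$
Given $B_2$, on $\mathcal N$ the shift $U'-B_0$ has bounded Cameron–Martin norm, by Lemma 8(b). The Schwarz inequality gives
$$
\mathbf E[Z(U')\mid B_2]\le C\big(\mathbf EZ(B_0)^2\big)^{1/2}\le m^C\,\mathsf R_m(\mathcal A)^{1/2}.
$$
Together with (3.3), this proves the lemma. $\blacksquare$

*Proof of Lemma 12.* Suppose the contrary. Put $B=B^1$, $R_i=2^{-1-i}$ and $d_i(x)=-\min_{I_2}S_{R_i}\theta_xB$. Fix a small $\delta>0$. The set
$$
E_m=\Big\{x\in\mathbb R/\mathbb Z:\sum_{i=0}^md_i(x)^2\le\delta^4m\Big\}
$$
then satisfies $\mathbf E\mu_{B,1}(E_m)\to1$.

Divide the circle into $2^{m+2}$ equal arcs. Suppose that one of them, $I$, with center $x_I$, contains a point $x\in E_m$. Put $n_i=\lfloor d_i(x)/\delta\rfloor+1$. Then $\sum(n_i-1)^2\le\delta^2m$, and there are at most $e^{C\delta m}$ such integer vectors.

Take a smooth $\chi\ge0$, equal to $1$ for $\frac12\le|t|\le1$ and supported in $\frac14\le|t|\le\frac32$. Let $\gamma$ be the periodization of
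$$
\delta\sum_{i=0}^mn_iR_i^H\chi\Big(\frac{t-x_I}{R_i}\Big).
$$
It vanishes on $I$, and $|\gamma|_*^2\le C\delta^2m$. By the choice of $n_i$, we have $B+\gamma>B(x)$ at all points at distance at least $R_m/2$ from $x_I$. So all minimizers of $B+\gamma$ lie in a prescribed arc of length $R_m$.

For $B$ itself this event has probability at most $R_m$, by rotation invariance. Hence (2.2) with $\eta=\delta$ gives
$$
\mathbf P(I\cap E_m\ne\emptyset)\le2^{-m}e^{C\delta m}.
$$
The expected number of arcs meeting $E_m$ is thus at most $4e^{C\delta m}$.

On the other hand, Jensen's formula at a point $x$ of the support gives
$$
\mu_{B,1}(x+I_r)\le\max_{|z-x|=2r}\big(\widehat B(z)-B(x)\big)+4\pi r .
$$
Since $\widehat B$ is Hölder continuous of order $3H/4$, with probability tending to one every arc has mass at most $2^{-mH/2}$. For small $\delta$ this yields $\mathbf E\mu_{B,1}(E_m)\to0$, a contradiction. $\blacksquare$

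*Proof of Lemma 13.* (a) Dilations and mixtures clearly preserve (2.7). It suffices to check (2.7) for bounded continuous $\Phi$ that vanish unless $|t|\le L$ and $\mu_h(I_{3L})\le L'$, for some $L,L'$. For such $\Phi$, both inner integrals are bounded continuous functions of $\omega$. So the identity passes to weak limits.

For the triples of Theorem 3(i), exchange the two $\mu$-distributed points $x$ and $x+r_nt$. The two sides then differ only through points $x$ within distance $Lr_n$ of $\partial J_0$. Their contribution tends to zero because $\mu$ has no atoms.

(b) Take $\Phi(\omega,t)=\mathbf 1_{\mathcal A^c}(\omega)$.

(c) Put $\xi(\omega)=\min(1,\nu(I_L))\,\mathbf 1\{\mu_h(I_{2L})\le L'\}$. Let $I=[-u,R-u)$ with $u$ uniform on $[0,R]$. Apply (2.7) to the $u$-average of $\xi(\omega)\mathbf 1_I(t)/\mu_h(I)$, taken to be zero when $\mu_h(I)=0$. This gives
$$
\mathbf E\big[\xi;\ \mu_h(I)>0\big]=\mathbf E\,\frac1{\mu_h(I)}\int_I\xi(\theta_t\omega)\,\mu_h(dt)\le\mathbf E\min\Big(1,\frac{L'\nu(I_{R+L})}{\mu_h(I)}\Big).
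$$
The inequality follows from Fubini's theorem: within distance $L$ of any given point, the points $t$ with $\mu_h(t+I_{2L})\le L'$ have total mass at most $L'$.

Now $I\supset I_{\varepsilon R}$ with probability $1-2\varepsilon$. So the right side tends to zero, and $\mathbf P(\mu_h(I)=0)\to0$. Hence $\xi=0$ a.s. for all $L$ and $L'$. $\blacksquare$

*Proof of Lemma 14.* The space $\mathcal B_W$ satisfies the axioms of de Branges. It has no common real zeros, since a zero can be divided out. By [23, Thms. 22, 23], there are real entire functions $A,A_1$ such that $A_1/A$ has positive imaginary part in the upper half-plane and
$$
K_W(z,z')=\frac{A_1(z)\overline{A(z')}-A(z)\overline{A_1(z')}}{\pi(z-\bar z')}.
$$
They can be chosen so that the zeros $t_j$ of $A$ are real and simple, and the $K_W(\cdot,t_j)$ form an orthogonal basis.

Put $v=\log|A|^2$. Since $A(z)/(z-t_0)\in\mathcal B_W$, the upper bound follows from (3.1). Also
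$$
K_W(iY,iY)=|A(iY)|^2\,\frac{\operatorname{Im}(A_1/A)(iY)}{\pi Y},
$$
and the imaginary part lies between $c/Y$ and $CY$ for $Y\ge1$. This gives the estimate of $v(iY)$.

As $A$ has order less than one, $\partial_yv=\sum_j2y|t_j-z|^{-2}$. Consider the quadratic forms on $\mathcal B_W$
$$
\int\frac{|f(t)|^2e^{-W(t)}}{|t-z|^2}\,dt,\qquad\sum_j\frac{|f(t_j)|^2}{K_W(t_j,t_j)\,|t_j-z|^2}.
$$
Both are nonnegative with norm at most $y^{-2}$. On the hyperplane $f(z)=0$, both equal $\|f/(\cdot-z)\|^2$. Their traces, $\int\rho_W|t-z|^{-2}dt$ and $\sum_j|t_j-z|^{-2}$, therefore differ by at most $y^{-2}$. $\blacksquare$

*Proof of Lemma 15.* Write $\ell=\ell_n$. Local boundedness follows from (3.1), which also gives $\log K(z,z)\le C(1+|z|)^{H'}$. A function $f=\sum c_aK(\cdot,z_a)$ thus has zero type, and by Fatou's lemma
$$
\int|f|^2e^{-W}dt\le\sum_{a,b}c_a\bar c_bK(z_b,z_a).
$$
So the Hilbert space with kernel $K$ is contractively contained in $\mathcal B_W$. Equivalently, $K_W-K$ is nonnegative definite.

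To prove (2.8), choose points $t_j$ at which the distribution function of $\mu_{h_n}$ equals $j+\frac12$, with $t_{j+n}=t_j+\ell$. The difference $N(t)$ between their counting function and that distribution function is periodic, and $|N|\le\frac12$. Put
$$
f_0(z)=c\prod_{j=1}^n\sin\frac{\pi(z-t_j)}\ell,\qquad u=\log|f_0|^2-h_n,
$$
with $c$ chosen so that $u(i)=0$. Integration by parts gives
$$
|\nabla u(z)|=2\Big|\int_{\mathbb R}\frac{N(t)\,dt}{(z-t)^2}\Big|\le\frac\pi{|y|},\qquad\text{so}\qquad|u(z)|\le\pi\log\frac{C(1+|z|)^2}{|y|}.
$$

For real $t$, average $\log|f_0|^2$ over the circle with center $t$ and radius $(2+|t|)^{-1/\alpha}$. On that circle $\widehat W_n\le W_n(t)+C$. Hence
$$
|f_0(t)|^2e^{-W_n(t)}\le C(2+|t|)^b,
$$
with $b$ depending only on $\alpha$. The same averaging bounds $f_0$ on compact sets, uniformly in $n$.

Fix an odd $q$ with $2q>b+1$. Since $\mu_h(\mathbb R)=\infty$, some fixed interval $I_{L_1}$ contains $q$ of the points $t_j$ for all large $n$. Divide $f_0$ by the corresponding factors $(\ell/\pi)\sin(\pi(z-t_j)/\ell)$. Because $q$ is odd, the quotient $f$ lies in $\mathcal T_n$.

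Each removed factor is comparable to $|z|$ for $2L_1\le|z|\le\ell/2$. In the disc $|z|\le2L_1$, the maximum principle bounds $f$. Therefore $\|f\|\le C$, while
$$
|f(iY)|^2\ge cY^{-C}e^{h_n(iY)},\qquad1\le Y\le\ell/2 .
$$
As $K_n(z,z)\ge|f(z)|^2/\|f\|^2$, this proves (2.8). It also shows that $K(iY,iY)>0$ for $Y\ge1$.

For (2.9) we use Heine's formula. As a function of $z$, $K_n(z,z)$ is proportional to
$$
\int_{[0,\ell]^{n-1}}\prod_j\Big|\sin\frac{\pi(z-s_j)}\ell\Big|^2\prod_{j<k}\sin^2\frac{\pi(s_j-s_k)}\ell\prod_je^{-W_n(s_j)}ds_j .
$$
The normalized integrand is the determinantal law of the subspace $\{f\in\mathcal T_n:f(z)=0\}$. Its one-point density is $\rho_n(t)=K_n(t,t)e^{-W_n(t)}$ minus a probability density on a period. Since
$$
\partial_y\log\Big|\sin\frac{\pi(z-t)}\ell\Big|^2=\sum_{k\in\mathbb Z}\frac{2y}{|z-t-k\ell|^2},
$$
differentiation gives
$$
0\le\mathcal P[\rho_n](z)-\partial_y\log K_n(z,z)\le C/y,\qquad0<y\le\ell .
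$$

Along a subsequence, the positive harmonic functions $\mathcal P[\rho_n]$ converge to $\mathcal P[\rho]+c_0y$ with $c_0\ge0$. Integrating over $z=iy$, $1\le y\le Y$, we obtain (2.9) with the extra term $c_0(Y^2-1)/2$ on the left. The right side is at most $CY^{H'}$, so $c_0=0$. $\blacksquare$

## References

1. M. Poplavskyi, *Asymptotic behavior of the Verblunsky coefficients for the OPUC with a varying weight*, J. Math. Phys. **53** (2012).
2. M. Poplavskyi, *Universality at the edge for unitary matrix models*, arXiv:1306.6892.
3. P. Deift, T. Kriecherbauer, K. McLaughlin, S. Venakides, X. Zhou, *Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory*, Comm. Pure Appl. Math. **52** (1999).
4. L. Pastur, M. Shcherbina, *Bulk universality and related properties of Hermitian matrix models*, J. Stat. Phys. **130** (2008).
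5. K. McLaughlin, P. Miller, *The $\bar\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights*, Int. Math. Res. Not. (2008).
6. E. Levin, D. Lubinsky, *Universality limits in the bulk for varying measures*, Adv. Math. **219** (2008).
7. P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.
8. F. Hiai, D. Petz, *A large deviation theorem for the empirical eigenvalue distribution of random unitary matrices*, Ann. Inst. H. Poincaré Probab. Statist. **36** (2000).
9. C. Canali, M. Wallin, V. Kravtsov, *Non-universality in random matrix ensembles with soft level confinement*, arXiv:cond-mat/9409123.
10. T. Claeys, I. Krasovsky, O. Minakov, *Weak and strong confinement in the Freud random matrix ensemble and gap probabilities*, arXiv:2209.07253.
11. D. Lubinsky, *Universality limits for random matrices and de Branges spaces of entire functions*, J. Funct. Anal. **256** (2009).
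12. B. Eichinger, M. Lukić, H. Woracek, *Necessary and sufficient conditions for universality limits*, arXiv:2409.18045.
13. B. Persson, *Theory of rubber friction and contact mechanics*, J. Chem. Phys. **115** (2001).
14. G. Molchan, *Maximum of a fractional Brownian motion: probabilities of small values*, Comm. Math. Phys. **205** (1999).
15. C. Mönch, *Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion*, arXiv:2607.21374.
16. M. Hochman, *Dynamics on fractals and fractal distributions*, arXiv:1008.3731.
17. G. Last, H. Thorisson, *Invariant transports of stationary random measures and mass-stationarity*, Ann. Probab. **37** (2009).
18. V. Totik, *Weighted Approximation with Varying Weight*, Lecture Notes in Math. 1569, Springer, 1994.
19. E. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.
20. S. Bobkov, M. Ledoux, *From Brunn–Minkowski to Brascamp–Lieb and to logarithmic Sobolev inequalities*, Geom. Funct. Anal. **10** (2000).
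21. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.
22. W. Hayman, P. Kennedy, *Subharmonic Functions*, Vol. 1, Academic Press, 1976.
23. L. de Branges, *Hilbert Spaces of Entire Functions*, Prentice-Hall, 1968.
24. B. Levin, *Lectures on Entire Functions*, Amer. Math. Soc., 1996.
25. T. Shirai, Y. Takahashi, *Random point fields associated with certain Fredholm determinants I*, J. Funct. Anal. **205** (2003).
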